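\documentclass[a4paper,12pt]{article}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\SDiff}{\mathrm{SDiff}}

\title{Isolated steady flows of an ideal fluid\\ on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

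\begin{document}
\maketitle

\begin{abstract}
We construct a real-analytic steady Euler flow on a two-dimensional torus such that every steady flow uniformly close to it is a multiple of it. The metric can be taken arbitrarily close to the flat one. Hence the conjecture of Drivas and Elgindi that smooth two-dimensional steady flows are never isolated fails on Riemannian surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

Arnold showed in 1966 that steady flows of an ideal fluid are the critical points of the kinetic energy on coadjoint orbits of the group of volume-preserving diffeomorphisms \cite{Arnold,AK}. On surfaces, generic orbits were classified in \cite{IKM,Kirillov}. They depend on a functional parameter, a measure on the Reeb graph of the vorticity. A non-degenerate critical point should survive when the orbit is varied, so one expects steady flows to come in families with a functional parameter as well. Choffrut and \v Sver\'ak \cite{CS} proved this on an annulus under non-degeneracy assumptions. Drivas and Elgindi \cite{DE} conjectured that a much weaker statement holds with no such assumptions: a smooth steady flow in dimension two is never isolated, even modulo multiplication by constants. We consider two questions:
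\begin{enumerate}
\item Can a smooth steady flow on a surface be isolated?
\item If it can, what happens to the set of steady flows near it when the metric changes?
\end{enumerate}

Further flexibility results for two-dimensional steady flows can be found in \cite{CDG,EH}, and the orbits that contain a steady flow for some metric are described in \cite{IK}. Isolated steady flows are known in two situations. Enciso, Kepplinger and Peralta-Salas \cite{EKP} found smooth ones on certain closed Riemannian three-manifolds. Those flows have chaotic streamlines, which do not exist on a surface. Enciso, Fern\'andez and Nualart \cite{EFN} recently found steady flows on annular domains that are isolated in the $L^\infty$ topology of the vorticity. Their vorticity is discontinuous, and they record the smooth case as open.

We answer both questions in Theorem~\ref{thm:main}. There is a real-analytic metric on the torus, as close to the flat metric as we wish, that has a real-analytic steady flow $u_*$ with the following property: every steady flow with square-integrable vorticity whose \emph{velocity is uniformly close} to $u_*$ is a multiple of $u_*$. In particular, $u_*$ is isolated in all the usual finer topologies. Such flows approximate, in the energy norm, any shear flow without stagnation points. The metric belongs to a one-parameter family. On one side of it there are no steady flows near $u_*$, and on the other side there is an infinite-dimensional family of them. Our construction needs the freedom to choose the metric, as does that of \cite{EKP}. We do not settle the conjecture for Euclidean domains or for the flat torus.

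The mechanism differs from those of \cite{EKP,EFN}. On the flat torus every shear flow is steady. After the metric is perturbed, a shear flow persists if and only if its profile satisfies one scalar equation, which is an identity of Kazdan--Warner type \cite{KW}. One equation on an infinite-dimensional space usually leaves infinitely many solutions. We choose the perturbation so that the left-hand side has a strict minimum, equal to zero. The main point is to make its second variation positive at all frequencies. The other tools are classical: von Mises coordinates, in which the problem becomes a variational problem on a torus of the kind studied by Moser \cite{Moser}, the Lyapunov--Schmidt reduction, and Angenent's parameter trick \cite{Angenent}.

Section~\ref{sec:local} reduces the steady Euler equation near a shear flow to one scalar equation. In Section~\ref{sec:obstruction} we compute this equation for almost flat metrics and construct a perturbation with positive second variation. Section~\ref{sec:isolated} contains the main theorem and its consequence for coadjoint orbits. Open questions are collected in Section~\ref{sec:conclusion}, and Appendix~\ref{app} recalls Arnold's variational principle.

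\section{Local description of steady flows}\label{sec:local}

\subsection{Preliminaries}

Let $\T=\R/2\pi\mathbb Z$ and $M=\T^2$. We equip $M$ with a metric $g=\rho\,(dx^2+dy^2)$, where $\rho$ is a smooth positive function. The symbols $\nabla$, $\dv$, $\Delta$ refer to the flat metric unless they are marked with $g$.

\begin{definition}
A \emph{steady flow} is a vector field $u\in C^0\cap H^1$ such that $\dv_g u=0$ and $\nabla^g_u u=-\nabla^g p$ for some $p\in H^1$. It is \emph{isolated} if all steady flows in some $C^0$-neighbourhood of $u$ are constant multiples of $u$.
\end{definition}

A divergence-free field has the form $u=\rho^{-1}(\psi_y\partial_x-\psi_x\partial_y)$, where the stream function $\psi$ is defined on $\R^2$ and has periodic differential. In terms of the Bernoulli function $B=p+\frac12|u|_g^2$, the steady equation reads
\begin{equation}\label{eq:bernoulli}
\rho\,dB=(\Delta\psi)\,d\psi .
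\end{equation}
If $\psi_y>0$, then $(x,\psi)$ is a global $C^1$ chart on $\R^2$, and \eqref{eq:bernoulli} shows that $B=P(\psi)$ for some $P\in H^1_{\rm loc}(\R)$.

\subsection{Streamline coordinates}

By a \emph{pair} $(Z,\eta)$ we mean a positive function $Z\in C^0(\T)$ together with a function $\eta\in C^1(M)$ of the variables $(x,t)$ such that $\int_M\eta=0$ and $1+\eta_t>0$. Put $Y=t+\eta$. A pair defines a stream function $\psi$ and a function $P$ by
\[
\psi(x,Y(x,t))=\Psi(t):=\int_0^t\sqrt Z,\qquad P(\Psi(t))=\tfrac12Z(t).
\]
Thus $t$ labels the streamlines $y=Y(x,t)$. For $\rho=1$ and $\eta=0$ we get the shear flow $\sqrt{Z(y)}\,\partial_x$. Consider the functional
\[
J(Z,\eta)=\frac12\int_M Z(t)\Big(\frac{1+Y_x^2}{Y_t}+\rho(x,Y)\,Y_t\Big)\,dx\,dt .
\]
It is linear in $Z$, so it is defined for $Z$ of any sign. Primes on $J$ denote derivatives with respect to $\eta$. In particular,
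\begin{equation}\label{eq:firstvar}
J'(Z,\eta)[\theta]=\int_M Z\Big(\frac{Y_x}{Y_t}\,\theta_x-\frac{1+Y_x^2}{2Y_t^2}\,\theta_t+\frac12\,\partial_t\big(\rho(x,Y)\theta\big)\Big)\,dx\,dt .
\end{equation}
A pair is \emph{critical} if \eqref{eq:firstvar} vanishes for all $\theta\in C^1(M)$, constants included.

\begin{proposition}\label{prop:pairs}
\leavevmode
\begin{enumerate}[(i)]
\item A smooth critical pair defines a smooth steady flow without zeros.
\item Let $(Z_0,\eta_0)$ be a smooth critical pair for $\rho_0$, with $Z_0$ non-constant, and let $u_0$ be its flow. Suppose that $\rho_i\to\rho_0$ in $C^\infty$, that $u_i$ is a steady flow for $\rho_i$, and that $u_i\to u_0$ uniformly. Then for large $i$ a positive multiple of $u_i$ is defined by a critical pair $(Z_i,\eta_i)$ for $\rho_i$, and
\[
\int_\T Z_i=\int_\T Z_0,\qquad \|Z_i-Z_0\|_{C^0}+\|\eta_i-\eta_0\|_{C^1}\to0 .
\]
\end{enumerate}
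\end{proposition}

\begin{proof}
For $\Theta\in C^1(M)$ put
\[
I(\Theta)=\int_M\Big(\psi_x\psi_y\Theta_x+\tfrac12(\psi_y^2-\psi_x^2)\Theta_y-P(\psi)\,\partial_y(\rho\Theta)\Big)\,dx\,dy .
\]
If $d\psi$ and $P(\psi)$ belong to $H^1$, integration by parts gives
\[
I(\Theta)=-\int_M\big(\psi_y\Delta\psi-\rho\,\partial_yP(\psi)\big)\Theta\,dx\,dy .
\]
If $\psi$ and $P$ come from a pair, then $\psi_y=\sqrt Z/Y_t$ and $\psi_x=-\sqrt Z\,Y_x/Y_t$. The substitution $y=Y(x,t)$ then gives $I(\Theta)=-J'(Z,\eta)[\theta]$, where $\theta(x,t)=\Theta(x,Y(x,t))$. These two formulas prove (i).

We turn to (ii). For large $i$ we have $\partial_y\psi_i\ge c>0$, so $B_i=P_i(\psi_i)$. Normalize $\psi_i$ so that $\psi_i\to\psi_0$ in $C^1_{\rm loc}$. The pressure satisfies $\int p\,\Delta_g\varphi=-\int(\nabla^g)^2\varphi(u,u)$ for all smooth $\varphi$. By elliptic estimates, $B_i\to B_0$ in $L^2$ after adding suitable constants.

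First we show that the streamlines of $u_i$ are closed graphs over the $x$-circle. Let $a_i$ and $b_i$ be the periods of $d\psi_i$ in $x$ and in $y$. Then $a_i\to0$ and $b_i\to b_0>0$, and both numbers are periods of $P_i$. Suppose that $a_i\ne0$ along a subsequence. The mean of $P_i$ is $\bar P_i=(2\pi b_i)^{-1}\int_MB_i\,\partial_y\psi_i$, and it converges to some $\bar P$. In the same way, the mean of $|P_i-\bar P_i|$ is bounded. So the primitive $Q_i$ of $P_i-\bar P_i$ with $Q_i(0)=0$ is periodic and satisfies $|Q_i|\le C|a_i|$. Therefore
\[
(B_i-\bar P_i)\,\partial_y\psi_i=\partial_y\,Q_i(\psi_i)\to0
\]
in the sense of distributions. Hence $B_0=\bar P$, which is impossible because $Z_0$ is not constant. Thus $a_i=0$ for large $i$.

Next we show that $P_i$ converges uniformly. Write the level $\psi_i=s$ as $y=y_i(x,s)$, and put
\[
K_i(s)=\frac12\int_\T|\nabla\psi_i|^2(x,y_i(x,s))\,dx,\qquad R_i(s)=\int_\T\rho_i(x,y_i(x,s))\,dx .
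\]
The equations $I(\Theta)=0$ with $\Theta=\theta(\psi_i)$ say that $K_i'=R_iP_i'$ in the weak sense. Hence
\[
P_i(s)=\frac{K_i(s)}{R_i(s)}+\int_0^s\frac{K_iR_i'}{R_i^2}+\mathrm{const}.
\]
The functions $K_i$, $R_i$ and $R_i'$ converge locally uniformly. So $P_i\to P_0$ locally uniformly, after adding constants.

Finally we introduce the labels. The integral $\int_0^{b_i}(2(P_i-c))^{-1/2}ds$ increases strictly with $c<\min P_i$. For $i=0$ and $c=0$ it equals $2\pi$. So it equals $2\pi$ at a unique value $c_i$, and $c_i\to0$. Let $\Psi_i$ be the inverse of the function $s\mapsto\int_0^s(2(P_i-c_i))^{-1/2}$, and put
\[
Z_i=(\Psi_i')^2,\qquad \eta_i(x,t)=y_i(x,\Psi_i(t))-t .
\]
Then $Z_i\to Z_0$ in $C^0$ and $\eta_i\to\eta_0$ in $C^1$. A shift of the label $t$ by a constant tending to zero makes the mean of $\eta_i$ vanish. Multiplying $u_i$ by a constant tending to one gives $\int Z_i=\int Z_0$. The pair is critical because $I$ vanishes, and $I$ does not change when a constant is added to $P$.
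\end{proof}

\subsection{Reduction to one equation}\label{sec:reduction}

Fix a smooth positive function $Z_*$. Let $\rho$ run over a real-analytic finite-parameter family of real-analytic functions, near a parameter value at which $\rho=1$. Let $Z$ run over a small neighbourhood of $Z_*$ in the H\"older space $C^{1/2}(\T)$. A subscript $0$ on a function space means zero mean.

For $\rho=1$ we have
\[
J'(Z,0)=0,\qquad J''(Z,0)[\xi,\theta]=\int_MZ\,\nabla\xi\cdot\nabla\theta .
\]
By Schauder theory and the implicit function theorem, there is a unique small $\eta=\eta(Z)\in C^{1,1/2}_0(M)$ such that
\begin{equation}\label{eq:eta}
J'(Z,\eta)[\theta]=0\qquad\text{for all }\theta\in H^1_0 .
\end{equation}
The form $J''(Z,\eta)$ is coercive on $H^1_0$, and there is a unique $\zeta\in C^{1,1/2}_0(M)$ such that
\begin{equation}\label{eq:zeta}
J''(Z,\eta)[1+\zeta,\theta]=0\qquad\text{for all }\theta\in H^1_0 .
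\end{equation}
For $z\in L^2(\T)$ define $Sz\in H^1_0$ by requiring $J''(Z,\eta)[Sz,\theta]=-J'(z,\eta)[\theta]$ for all $\theta\in H^1_0$. The functions $\eta,\zeta$ and the bounded operator $S\colon L^2\to H^1_0$ depend analytically on $(\rho,Z)$.

\begin{definition}
The \emph{obstruction} is the number
\begin{equation}\label{eq:M}
\cM(Z)=J'(Z,\eta(Z))[1]=\frac12\int_MZ\;\partial_t\big(\rho(x,Y)\big)\,dx\,dt .
\end{equation}
\end{definition}

The pair $(Z,\eta(Z))$ is critical if and only if $\cM(Z)=0$. In the original coordinates this is the equation $\int_M\rho_yB\,dx\,dy=0$. Since $\eta(cZ)=\eta(Z)$, the obstruction is homogeneous of degree one.

\begin{lemma}\label{lem:derivs}
The derivatives of the obstruction are
\begin{align*}
d\cM(Z)[z]&=J'(z,\eta)[1+\zeta]=:\int_\T G(Z)\,z\,dt,\\
d^2\cM(Z)[z,z]&=J'''(Z,\eta)[1+\zeta,Sz,Sz]+2J''(z,\eta)[1+\zeta,Sz].
\end{align*}
The gradient $G(Z)$ is an analytic function of $(\rho,Z)$ with values in $C^{1/2}(\T)$. The Hessian $d^2\cM(Z)$ is an analytic function of $(\rho,Z)$ with values in the bounded quadratic forms on $L^2(\T)$.
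\end{lemma}

\begin{proof}
Fix $Z$ and the corresponding $\zeta$. By \eqref{eq:eta}, we have $\cM(\tilde Z)=J'(\tilde Z,\eta(\tilde Z))[1+\zeta]$ for all $\tilde Z$ near $Z$. Differentiate this twice at $\tilde Z=Z$, using $d\eta(Z)=S$. The terms in which $J''(Z,\eta)[1+\zeta,\,\cdot\,]$ is applied to a derivative of $\eta(\tilde Z)$ vanish by \eqref{eq:zeta}. This gives both formulas. The last two statements follow from them, because $\eta$ and $\zeta$ are analytic with values in $C^{1,1/2}$, and $S$ is analytic with values in the bounded operators $L^2\to H^1$.
\end{proof}

The next proposition concerns pairs that are close only in $C^0\times C^1$. Such pairs are not covered by the implicit function theorem above.

\begin{proposition}\label{prop:criterion}
Suppose that $G(Z_0)$ is a constant $\Lambda$ and that $d^2\cM(Z_0)[z,z]\ge2c\|z\|_{L^2}^2$ on $L^2_0(\T)$, where $c>0$. Put $\eta_0=\eta(Z_0)$. There are $\delta,C>0$, depending only on $c$, on $Z_*$ and on the family of metrics, with the following property. Every critical pair $(Z,\eta)$ with
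\[
\int_\T Z=\int_\T Z_0,\qquad\|Z-Z_0\|_{C^0}+\|\eta-\eta_0\|_{C^1}<\delta
\]
satisfies
\[
\Lambda\int_\T Z_0+\frac c2\,\|Z-Z_0\|_{L^2}^2\le0,\qquad\|\eta-\eta_0\|_{H^1}\le C\|Z-Z_0\|_{L^2}.
\]
\end{proposition}

\begin{proof}
Put $z=Z-Z_0$ and $\xi=\eta-\eta_0$. We measure $z$ in $L^2$, and $\xi,\theta$ in $H^1$. The integrand of \eqref{eq:firstvar} is linear in $Z$, linear in $(\theta,\nabla\theta)$ and smooth in $(\eta,\nabla\eta)$. Taylor's formula and \eqref{eq:eta} give, for $\theta\in H^1_0$,
\[
0=J'(Z,\eta)[\theta]=J''(Z_0,\eta_0)[\xi,\theta]+J'(z,\eta_0)[\theta]+O\big(\delta(\|z\|+\|\xi\|)\|\theta\|\big).
\]
By coercivity, $\|\xi-Sz\|\le C\delta(\|z\|+\|\xi\|)$. For small $\delta$ it follows that $\|\xi\|\le C\|z\|$ and $\|\xi-Sz\|\le C\delta\|z\|$.

Now use the test function $1+\zeta$, with $\zeta$ taken at $Z_0$, and expand one order further. Since $1+\zeta$ is bounded in $C^1$, we get
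\begin{align*}
0={}&J'(Z_0,\eta_0)[1+\zeta]+J''(Z_0,\eta_0)[1+\zeta,\xi]+J'(z,\eta_0)[1+\zeta]\\
&+\tfrac12J'''(Z_0,\eta_0)[1+\zeta,\xi,\xi]+J''(z,\eta_0)[1+\zeta,\xi]+O(\delta\|z\|^2).
\end{align*}
The first term is $\cM(Z_0)$, which equals $\Lambda\int Z_0$ by homogeneity. The second term vanishes by \eqref{eq:zeta}, and the third equals $\Lambda\int z=0$. By Lemma~\ref{lem:derivs}, the second line equals $\frac12d^2\cM(Z_0)[z,z]+O(\delta\|z\|^2)$. Hence $\Lambda\int Z_0+(c-C\delta)\|z\|^2\le0$.
\end{proof}

It remains to find a metric for which $\cM$ has a critical point with positive Hessian.

\section{The obstruction for almost flat metrics}\label{sec:obstruction}

\subsection{The leading term}

In this section
\begin{equation}\label{eq:rho}
\rho=1+\eps\gamma(x,y)+\eps^2m(y),\qquad\int_\T\gamma\,dx=0 .
\end{equation}
We describe $\gamma$ by a function $\sigma$ with zero mean in $x$, setting
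\[
\Gamma=-2\Delta^{-1}\sigma,\qquad\gamma=\Gamma_x,\qquad A=\tfrac12(\Gamma_t,-\Gamma_x).
\]
Here and below, the second argument of these functions is called $t$. Note that $\partial_xA_2-\partial_tA_1=\sigma$. Define
\[
E(Z,\sigma)=\min_{\theta\in H^1_0}\frac12\int_MZ\,|A-\nabla\theta|^2,\qquad F(Z)=\frac d{ds}\Big|_{s=0}E\big(Z,\sigma(\cdot,\cdot+s)\big).
\]

\begin{lemma}\label{lem:leading}
We have $\cM=\eps^2\cN$, where $\cN$ is analytic up to $\eps=0$, and
\[
\cN|_{\eps=0}(Z)=F(Z)+\int_\T Z\mu'\,dt,\qquad\mu=\pi m-\frac12\int_\T|A|^2\,dx .
\]
The gradient and the Hessian of $\cN$ are analytic up to $\eps=0$, with values in the spaces of Lemma~\ref{lem:derivs}.
\end{lemma}

\begin{proof}
Write $\eta(Z)=\eps\eta_1+O(\eps^2)$. The term of order $\eps$ in \eqref{eq:M} vanishes because $\gamma$ has zero mean in $x$. So $\cM$, its gradient and its Hessian are all divisible by $\eps^2$.

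Integration by parts in $x$ gives
\[
\frac12\int_MZ\,\partial_t(\gamma\theta)=-\int_MZ\,A\cdot\nabla\theta .
\]
Hence the term of order $\eps$ in \eqref{eq:eta} says that $\eta_1$ is the minimizer in the definition of $E$. The same identity, with $\gamma_t$ in place of $\gamma$, shows that the coefficient of $\eps^2$ in \eqref{eq:M} is
\[
\frac12\int_MZ\,\partial_t(\gamma_t\eta_1+m)=-\int_MZ\,A_t\cdot\nabla\eta_1+\pi\int_\T Zm' .
\]
On the other hand, $F(Z)=\int_MZ\,(A-\nabla\eta_1)\cdot A_t$. Comparing the two expressions finishes the proof.
\end{proof}

The function $\mu'$ can be any function with zero mean, and it does not affect the Hessian. So it can cancel the gradient of $F$ at a point $Z$ provided that $dF(Z)[1]=0$. We now compute this number and the Hessian. Take
\begin{equation}\label{eq:sigma}
\sigma=\sum_j\RE\big(\sigma_j(t)e^{in_jx}\big),
\end{equation}
a finite sum with distinct positive integers $n_j$. For smooth $Z$, put $\kappa=Z'/Z$ and
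\[
L_j\chi=-\chi''-(\kappa\chi)'+n_j^2\chi,\qquad H_j=-\partial_t^2+n_j^2+\tfrac14\kappa^2+\tfrac12\kappa' .
\]
Both operators are invertible on $\T$. Indeed, $L_j$ is the operator $-\partial_tZ^{-1}\partial_t+n_j^2Z^{-1}$ applied to $Z\chi$, and $\sqrt Z\,H_j\sqrt Z=-\partial_tZ\partial_t+n_j^2Z$. We write $\langle\cdot,\cdot\rangle$ for the Hermitian product in $L^2(\T)$.

\begin{lemma}\label{lem:F}
Let $\chi_j=L_j^{-1}\sigma_j$ and $\tilde\chi_j=L_j^{-1}\sigma_j'$. For a variation $z$, put $r=z/Z$ and $f=\sqrt Z\,r'$. Then
\begin{align}
dF(Z)[1]&=\pi\sum_j\RE\Big(\langle\chi_j'+\kappa\chi_j,\tilde\chi_j'+\kappa\tilde\chi_j\rangle+n_j^2\langle\chi_j,\tilde\chi_j\rangle\Big),\label{eq:dF}\\
d^2F(Z)[z,z]&=-2\pi\sum_jn_j^2\,\RE\big\langle H_j^{-1}(\chi_jf),\tilde\chi_jf\big\rangle .\label{eq:d2F}
\end{align}
\end{lemma}

\begin{proof}
The field $v=A-\nabla\eta_1$ has zero mean in $x$, its curl is $\sigma$, and $\dv(Zv)=0$. Hence $Zv=(\varphi_t,-\varphi_x)$, where $-\dv(Z^{-1}\nabla\varphi)=\sigma$. That is,
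\[
\varphi=\sum_j\RE\big(Z\chi_je^{in_jx}\big).
\]
Expanding the minimum that defines $E$ to second order in $z$, we find
\begin{equation}\label{eq:dE}
d_ZE[z]=\frac12\int_Mz\,\frac{|\nabla\varphi|^2}{Z^2},\qquad d_Z^2E[z,z]=-\int_MZ|\nabla\theta|^2 ,
\end{equation}
where $-\dv(Z\nabla\theta)=-\dv(zv)=r'\varphi_x$. In Fourier modes this becomes
\begin{align*}
d_ZE[1]&=\frac\pi2\sum_j\big(\|\chi_j'+\kappa\chi_j\|^2+n_j^2\|\chi_j\|^2\big),\\
d_Z^2E[z,z]&=-\pi\sum_jn_j^2\big\langle H_j^{-1}(\chi_jf),\chi_jf\big\rangle .
\end{align*}
When $\sigma$ is shifted in $t$ and $Z$ is kept fixed, the derivative of $\chi_j$ is $\tilde\chi_j$. This gives \eqref{eq:dF} and \eqref{eq:d2F}.
\end{proof}

\subsection{A positive second variation}

\begin{proposition}\label{prop:positive}
Let $U$ be a smooth positive function on $\T$, and let $\delta>0$. There are a non-constant positive trigonometric polynomial $Z_*$ with $\|\sqrt{Z_*}-U\|_{L^2}<\delta$, and a trigonometric polynomial $\sigma$ of the form \eqref{eq:sigma}, such that
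\begin{enumerate}[(i)]
\item $d^2F(Z_*)[z,z]\ge c\|z\|_{L^2}^2$ on $L^2_0(\T)$ for some $c>0$;
\item $dF(Z_*)[1]=0$.
\end{enumerate}
\end{proposition}

The idea is as follows. The function $E$ is concave in $Z$, so a short wave in $\sigma$ contributes positively to $d^2F$ where its amplitude decreases with $t$, and negatively where it increases. On a circle the amplitude has to do both. However, a wave that also oscillates in $t$ has little effect where the profile $Z$ is steep, so its amplitude can increase there at a small cost. We use three waves, with wave vectors proportional to
\[
(\nu_1,\ell_1)=(2,0),\qquad(\nu_2,\ell_2)=(1,0),\qquad(\nu_3,\ell_3)=(3,1).
\]
Given a function $k(t)$, put
\[
D_j=\nu_j^2+\ell_j^2-i\ell_jk,\qquad d_j=(\xi+\ell_j)^2+\nu_j^2+\tfrac14k^2 ,
\]
where $\xi\in\R$ is the frequency variable. We first isolate the algebraic part of the argument.

\begin{lemma}\label{lem:symbol}
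Let $I\subset\T$ be an open interval. There are a smooth function $k\not\equiv0$ with a periodic non-positive primitive supported in $I$, and smooth functions $\alpha_1,\alpha_2,\alpha_3$ with zero mean, depending affinely on a parameter $\vartheta\in[0,\vartheta_1]$, such that
\begin{enumerate}[(i)]
\item for some $c>0$ and all $t,\xi,\vartheta$,
\[
q(t,\xi):=\sum_j\frac{\nu_j^2\,\alpha_j}{|D_j|^2\,d_j}\ge\frac c{1+\xi^2};
\]
\item the number
\[
W(\vartheta):=\sum_j\int_\T\alpha_j\,\frac{\nu_j^2+\ell_j^2+k^2}{|D_j|^2}\,dt
\]
is positive at $\vartheta=0$ and negative at $\vartheta=\vartheta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose disjoint closed intervals $I_1,I_2\subset I$ and a smooth function $k_0$ that equals $1$ on $I_1$, equals $2$ on $I_2$, and has a periodic non-positive primitive supported in $I$. Let $\beta_i\ge0$ be a smooth function supported in $I_i$ with integral one. Put
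\[
k=Kk_0,\qquad\varrho=\frac{100+4K^2}{100+K^2},\qquad\vartheta_1=5+\frac1{2\pi}\int_\T k_0^2,
\]
where $K$ is large. We define $\alpha_j$ through the functions $w_j=\nu_j^2\alpha_j/|D_j|^2$, that is,
\[
w_1=\frac{\alpha_1}4,\qquad w_2=\alpha_2,\qquad w_3=\frac{9\alpha_3}{100+k^2}.
\]
Take
\[
w_1=\frac1{2\pi}-3\beta_1+2\beta_2-w_2,\qquad w_2=\vartheta(\beta_1-\beta_2),\qquad w_3=\varrho\beta_1-\beta_2 .
\]
All three $\alpha_j$ have zero mean. For $\alpha_3$ this is due to the choice of $\varrho$.

We have $q=\sum w_j/d_j$ and $\sum w_j=\frac1{2\pi}+(\varrho-3)\beta_1+\beta_2$. On $I_1\cup I_2$ we have $d_j/d_1=1+O(K^{-1})$ uniformly in $\xi$. Therefore
\[
d_1q\ge\frac1{2\pi}+(\varrho-3-CK^{-1})\beta_1+(1-CK^{-1})\beta_2 .
\]
Since $\varrho\to4$ as $K\to\infty$, this proves (i).

The three weights in $W$ are $(4+k^2)/16$, $1+k^2$ and $1-90/(100+k^2)$. Using $\int\alpha_j=0$, we obtain
\[
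W=\frac14\int w_1k^2+\int w_2k^2-10\int w_3=\frac{K^2}4(\vartheta_1-9\vartheta)-10(\varrho-1).
\]
This proves (ii) for large $K$.
\end{proof}

We use two standard facts of the semiclassical calculus on the circle, with small parameter $h$; see \cite[Chapters 4 and 14]{Zworski}. First, an elliptic operator of order $2$ has, for small $h$, an inverse of order $-2$ with the reciprocal principal symbol. Second, there is the G\aa rding inequality: if an operator $\mathcal P$ of order $-2$ has a principal symbol with real part at least $c(1+\xi^2)^{-1}$, then for small $h$
\[
\RE\langle\mathcal Pf,f\rangle\ge\tfrac c2\,\big\langle(1-h^2\partial_t^2)^{-1}f,f\big\rangle .
\]

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Apply Lemma~\ref{lem:symbol} to a short interval $I$. Let $\hat k\le0$ be the primitive of $k$ supported in $I$. Choose smooth positive functions $a_j$, depending smoothly on $\vartheta$, with $(a_j^2)'=-\alpha_j$. For a large integer $N$, put $h=1/N$ and
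\[
Z=U^2e^{N\hat k},\qquad n_j=N\nu_j,\qquad\sigma_j=N^2a_je^{iN\ell_jt}.
\]
Then $\kappa=Nk+2U'/U$. Also $\sqrt Z=U$ outside $I$ and $0<\sqrt Z\le U$ on $I$. So $\|\sqrt Z-U\|_{L^2}<\delta$ for all $N$ if $I$ is short enough. All estimates below are uniform in $\vartheta$.

Since $\sigma_j'=iN\ell_j\sigma_j+N^2a_j'e^{iN\ell_jt}$, we can write
\[
\chi_j=b_je^{iN\ell_jt},\qquad\tilde\chi_j=iN\ell_j\chi_j+\tilde b_je^{iN\ell_jt}.
\]
Here $b_j$ and $\tilde b_j$ solve $\mathcal L_jb_j=a_j$ and $\mathcal L_j\tilde b_j=a_j'$, with
\[
\mathcal L_j=h^2e^{-iN\ell_jt}L_je^{iN\ell_jt}=D_j+h\mathcal R_j .
\]
The operator $\mathcal R_j$ is a differential operator whose coefficients are smooth in $t$ and polynomial in $h$. Because $D_j$ does not vanish, these equations have formal solutions in powers of $h$. For large $N$,
\[
\RE\langle L_j\chi,\chi\rangle=\|\chi'\|^2+\int(n_j^2-\tfrac12\kappa')|\chi|^2\ge\tfrac12n_j^2\|\chi\|^2 ,
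\]
so $\mathcal L_j^{-1}$ is bounded on $L^2$ uniformly in $h$. The true solutions therefore differ from sufficiently long truncations of the formal ones by any prescribed power of $h$ in $L^2$. By the equation, the same holds for their derivatives. Thus
\begin{equation}\label{eq:b}
b_j=\frac{a_j}{D_j}+O(h),\qquad\tilde b_j=\frac{a_j'}{D_j}+O(h)\qquad\text{in }C^\infty(\T).
\end{equation}

The term $iN\ell_j\chi_j$ of $\tilde\chi_j$ contributes nothing to \eqref{eq:dF} or to \eqref{eq:d2F}, because its contribution is purely imaginary. So \eqref{eq:d2F} becomes
\[
d^2F(Z)[z,z]=-2\pi\sum_j\nu_j^2\,\RE\big\langle\mathcal H_j^{-1}(b_jf),\tilde b_jf\big\rangle,
\qquad\mathcal H_j=h^2e^{-iN\ell_jt}H_je^{iN\ell_jt}.
\]
The operator $\mathcal H_j$ is semiclassically elliptic with principal symbol $d_j$. By \eqref{eq:b}, the right-hand side has the form $\RE\langle\mathcal Pf,f\rangle$, where $\mathcal P$ has order $-2$ and principal symbol
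\[
-2\pi\sum_j\frac{\nu_j^2\,a_ja_j'}{|D_j|^2\,d_j}=\pi q .
\]
In the same way, \eqref{eq:dF} and \eqref{eq:b} give
\[
dF(Z)[1]=N^2\Big(-\frac\pi2\,W(\vartheta)+O(h)\Big).
\]

Fix $N$ so large that the G\aa rding inequality applies, that $dF(Z)[1]$ has opposite signs at $\vartheta=0$ and $\vartheta=\vartheta_1$, and that $Z$ is not constant. With constants depending on $N$, we then have
\[
d^2F(Z)[z,z]\ge c\|f\|_{H^{-1}}^2\ge c'\|r-\bar r\|_{L^2}^2 ,
\]
where $\bar r$ is the mean of $r$. If $z$ has zero mean, then $\int Zr=0$, so $|\bar r|\le C\|r-\bar r\|_{L^2}$. Hence (i) holds for $Z$ and all $\vartheta$.

Finally, replace $Z$ and the $\sigma_j$ by long partial sums of their Fourier series. By Lemma~\ref{lem:F}, the number $dF(Z)[1]$ and the bounded form $d^2F(Z)$ on $L^2$ depend continuously on $Z$ and $\sigma_j$ in $C^\infty$. So (i) and the change of sign persist. The intermediate value theorem gives a value of $\vartheta$ at which (ii) holds.
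\end{proof}

\section{Isolated steady flows}\label{sec:isolated}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $U$ be a smooth positive function on $\T$, let $\delta>0$, and let $l$ be a non-negative integer. There exist
\begin{itemize}
\item a real-analytic family of metrics $g_\tau=\rho_\tau(dx^2+dy^2)$ on $\T^2$, $|\tau|<\tau_0$, with $\|\rho_\tau-1\|_{C^l}<\delta$;
\item a real-analytic steady flow $u_*$ of the metric $g_0$, without zeros, such that $\|u_*-U(y)\partial_x\|_{L^2}<\delta$;
\item a neighbourhood $\cU$ of $u_*$ in the space of continuous vector fields,
\end{itemize}
for which the following statements hold.
\begin{enumerate}[(i)]
\item Every steady flow of $g_0$ in $\cU$ is a constant multiple of $u_*$.
\item For $\tau>0$, the metric $g_\tau$ has no steady flows in $\cU$.
\item For $\tau<0$, the metric $g_\tau$ has an infinite-dimensional family of smooth, pairwise non-proportional steady flows in $\cU$.
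\end{enumerate}
\end{theorem}

To pass from $\eps=0$ to $\eps>0$ we need the Hessian to be invertible in H\"older spaces. Let $Z_*$ and $\sigma$ be as in Proposition~\ref{prop:positive}, and let $T$ be the symmetric operator defined by $d^2F(Z_*)[z,z]=\langle Tz,z\rangle$.

\begin{lemma}\label{lem:fredholm}
We have $TZ_*=0$, and the map $(z,\lambda)\mapsto Tz-\lambda$ is an isomorphism $C^{1/2}_0(\T)\times\R\to C^{1/2}(\T)$.
\end{lemma}

\begin{proof}
The first claim holds because $F$ is homogeneous of degree one. By \eqref{eq:d2F}, the operator $T$ is a finite sum of terms $c_1\partial_tc_2H_j^{-1}c_3\partial_tc_4$ with smooth functions $c_i$. So it is the sum of a multiplication by a smooth function $w$ and a pseudodifferential operator of order $-1$. The latter is compact on $L^2$ and on $C^{1/2}$. Testing Proposition~\ref{prop:positive}(i) on rapidly oscillating functions shows that $w>0$. Hence our map is Fredholm of index zero. If $Tz=\lambda$ and $z$ has zero mean, then $\langle Tz,z\rangle=0$. So $z=0$ and $\lambda=0$.
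\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with the metric. By \eqref{eq:dE}, the gradient of $F$ at $Z_*$ is a real-analytic function on $\T$. By Proposition~\ref{prop:positive}(ii), it has zero mean. Choose a real-analytic $m$ in \eqref{eq:rho} so that $\mu'$ is the negative of this gradient. Then $Z_*$ is a critical point of $\cN|_{\eps=0}$, by Lemma~\ref{lem:leading}. Let $m_1$ be a periodic primitive of $Z_*-\bar Z_*$, where $\bar Z_*$ is the mean of $Z_*$. Consider the analytic family
\[
\rho_{\eps,\tau,s}(x,y)=1+\eps\gamma(x,y+s)+\eps^2(m+\tau m_1)(y+s).
\]
We solve the equations
\begin{equation}\label{eq:crit}
\eps^{-2}G(Z)=\lambda,\qquad\int_\T Z=\int_\T Z_*
\end{equation}
for $Z\in C^{1/2}(\T)$ and $\lambda\in\R$. Here $\eps^{-2}G$ is the gradient of $\cN$, so it is analytic up to $\eps=0$. At $\eps=\tau=s=0$, the pair $(Z_*,0)$ is a solution. By Lemma~\ref{lem:fredholm} and the implicit function theorem, there is a locally unique solution $Z_{\eps,\tau,s}$, $\lambda_{\eps,\tau,s}$, which is analytic in the three parameters.

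Differentiating \eqref{eq:crit} in $\tau$ at the origin gives $T\partial_\tau Z+\pi m_1'=\partial_\tau\lambda$. Pairing this with $Z_*$, we get
\[
\partial_\tau\lambda\int_\T Z_*=\pi\int_\T(Z_*-\bar Z_*)^2>0 .
\]
So there is an analytic function $\tau(\eps)$ with $\tau(0)=0$ and $\lambda_{\eps,\tau(\eps),0}=0$. Fix a small $\eps>0$, and write $\rho_\tau$, $Z_\tau$, $\lambda_\tau$ for the objects with parameters $(\eps,\tau(\eps)+\tau,0)$. Then $\lambda_\tau$ has the sign of $\tau$ for small $\tau$. By Lemma~\ref{lem:leading} and Proposition~\ref{prop:positive}(i),
\begin{equation}\label{eq:coercive}
d^2\cM(Z)[z,z]\ge\tfrac12c\,\eps^2\|z\|_{L^2}^2\qquad\text{on }L^2_0(\T)
\end{equation}
for all small $\tau$ and all $Z$ in a $C^{1/2}$-neighbourhood of $Z_0$.

Next we prove that $Z_\tau$ is real-analytic. The translate $Z_{\eps,\tau,0}(\cdot+s)$ solves \eqref{eq:crit} for the translated metric $\rho_{\eps,\tau,s}$. Its distance from $Z_*$ in $C^{1/2}$ is at most
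\[
\|Z_{\eps,\tau,0}-Z_*\|_{C^{1/2}}+\|Z_*(\cdot+s)-Z_*\|_{C^{1/2}},
\]
which is small. By local uniqueness, $Z_{\eps,\tau,0}(t+s)=Z_{\eps,\tau,s}(t)$. The right-hand side is analytic in $s$, and the claim follows.

By homogeneity,
\begin{equation}\label{eq:value}
\cM(Z_\tau)=\eps^2\lambda_\tau\int_\T Z_\tau .
\end{equation}
So the pair $(Z_0,\eta(Z_0))$ is critical for $\rho_0$. The function $\eta(Z_0)\in C^{1,1/2}$ is a weak solution of a quasilinear elliptic equation with analytic coefficients, so it is analytic \cite{Morrey}. By Proposition~\ref{prop:pairs}(i), this pair defines a real-analytic steady flow $u_*$ without zeros. As $\eps\to0$, we have $\rho_0\to1$ in $C^\infty$, $Z_0\to Z_*$ uniformly, and $u_*\to\sqrt{Z_*(y)}\,\partial_x$ uniformly. Thus, if $\eps$ is small and Proposition~\ref{prop:positive} was applied with a small enough $\delta$, the two approximation requirements hold and $Z_0$ is not constant.

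Now we prove (i) and (ii). Let $\tau_i\ge0$ tend to zero, and let $u_i$ be steady flows of $g_{\tau_i}$ that converge uniformly to $u_*$. It suffices to show that, for large $i$, we have $\tau_i=0$ and $u_i$ is a multiple of $u_*$. By Proposition~\ref{prop:pairs}(ii), a multiple of $u_i$ comes from a critical pair $(Z^i,\eta^i)$ with $\int Z^i=\int Z_*$, and these pairs converge to $(Z_0,\eta(Z_0))$ in $C^0\times C^1$. The pairs $(Z_{\tau_i},\eta(Z_{\tau_i}))$, formed with the metrics $g_{\tau_i}$, have the same limit. By \eqref{eq:crit} and \eqref{eq:coercive}, Proposition~\ref{prop:criterion} applies at $Z_{\tau_i}$ with constants independent of $i$. For large $i$ it gives
\[
\eps^2\lambda_{\tau_i}\int_\T Z_*+\frac{c\,\eps^2}8\,\|Z^i-Z_{\tau_i}\|_{L^2}^2\le0 .
\]
Both terms are non-negative. Hence $\tau_i=0$ and $Z^i=Z_0$. The second inequality of Proposition~\ref{prop:criterion} then gives $\eta^i=\eta(Z_0)$. So $u_i$ is a multiple of $u_*$.

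It remains to prove (iii), and for this we may decrease $\tau_0$. Fix a smooth $z\ne0$ with zero mean. For $\tau<0$, the function $s\mapsto\cM(Z_\tau+sz)$ is negative at $s=0$ by \eqref{eq:value}. Its derivative vanishes there by \eqref{eq:crit}. By \eqref{eq:coercive}, it is uniformly strictly convex on an interval that does not depend on $\tau$. So it has a simple positive zero, and this zero tends to $0$ as $\tau\to0$. A simple zero persists under all small smooth zero-mean perturbations of $z$. We obtain an infinite-dimensional family of smooth profiles $Z$ with $\cM(Z)=0$ and $\int Z=\int Z_*$. By elliptic regularity and Proposition~\ref{prop:pairs}(i), they define smooth steady flows, which lie in $\cU$ for small $|\tau|$. A flow determines its pair, since $c_i$ and the shift of the label in the proof of Proposition~\ref{prop:pairs} are unique. Multiplying a flow by a positive constant multiplies $Z$ by its square. So different profiles in our family give non-proportional flows.
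\end{proof}

\subsection{Steady flows on nearby coadjoint orbits}

Let $\SDiff(M)$ be the group of diffeomorphisms that preserve the area form of $g_0$. In view of Appendix~\ref{app}, statement (i) of the theorem can be rephrased as follows.

\begin{corollary}
Let $\mathcal O$ be a coadjoint orbit of $\SDiff(M)$ that contains no multiple of $u_*$. Then the kinetic energy of $g_0$, restricted to $\mathcal O$, has no critical points in $\cU$.
\end{corollary}

The orbits that meet $\cU$ form an infinite-dimensional family, since the distribution function of the vorticity is an invariant of the orbit. Only the one-parameter family obtained by rescaling $u_*$ contains steady flows in $\cU$. So no part of the local correspondence between orbits and steady flows found in \cite{CS} survives at $u_*$, apart from the scaling.

\section{Conclusion}\label{sec:conclusion}

We have shown that a two-dimensional steady flow can be isolated even when it is real-analytic, has no stagnation points, and lives on an almost flat surface. By Theorem~\ref{thm:main}, such a flow appears at the moment when a family of steady flows shrinks to a single ray and disappears. This requires tuning only one parameter of the metric. The following questions remain open.
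\begin{enumerate}[a)]
\item Is there a smooth isolated steady flow in a Euclidean domain or on the flat torus? In a domain only the boundary can be perturbed, and the short interior waves of Section~\ref{sec:obstruction} are not available.
\item Can an isolated steady flow lie on a simple Morse orbit in the sense of \cite{IKM,Kirillov}? The vorticity of $u_*$ is constant on its streamlines, so it has circles of critical points. An example on the sphere would require extending Section~\ref{sec:local} to flows with stagnation points.
\item What is the long-time behaviour of solutions that start near $u_*$? They cannot converge to a steady flow in $\cU$ other than a multiple of $u_*$.
\end{enumerate}

\appendix
\section{Steady flows and coadjoint orbits}\label{app}

We recall the standard facts from \cite{Arnold,AK} that were used above. Let $(M,g)$ be a closed oriented surface with area form $dA$. The regular dual of the Lie algebra of divergence-free fields is $\Omega^1(M)/d\Omega^0(M)$, and $\SDiff(M)$ acts on it by pull-backs. Each coset contains exactly one form $\alpha=u^\flat$ with $u$ divergence-free. We identify the coset with $u$. The kinetic energy is $\frac12\int_M|u|_g^2\,dA$.

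The vectors tangent to the orbit at $u$ are the cosets $[L_v\alpha]$, where $v$ is divergence-free. The derivative of the energy along such a vector is
\[
\int_M(L_v\alpha)(u)\,dA=\int_Md\alpha(v,u)\,dA=-\int_M(i_ud\alpha)(v)\,dA .
\]
It vanishes for all $v$ if and only if $i_ud\alpha=-dB$ for some function $B$. Since $(\nabla^g_uu)^\flat=i_ud\alpha+\frac12d|u|_g^2$, this is the steady Euler equation with $B=p+\frac12|u|_g^2$. For the metric $\rho\,(dx^2+dy^2)$ we have $\alpha=\psi_y\,dx-\psi_x\,dy$ and $i_ud\alpha=-\rho^{-1}(\Delta\psi)\,d\psi$, which gives \eqref{eq:bernoulli}.

\end{document}
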